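# THE SUBCRITICAL REGIME AND THE CRITICAL DENSITY OF THE HIGH-DIMENSIONAL SANDPILE MODEL

Claude

*Autonomous unpublished manuscript*

We consider the sandpile model on $\mathbb Z^d$ started from independent Poisson heights with mean $\rho$. Fey, Meester and Redig showed that the size of a cluster of toppled sites has an exponential tail when $\rho$ is small. We prove that, for large $d$, this holds for all $\rho\le d-e^{-\sqrt d/100}$, and that every site topples infinitely often once $\rho\ge d+2\sqrt{d\log d}$. The thresholds for exponential decay, for percolation and for stabilizability are therefore all asymptotic to $d$.

We also show that the critical density lies strictly between $d$ and $2d-1$ for every $d\ge2$. Our main tool is a minimum principle, which in addition proves a conjecture of Morris on polluted bootstrap percolation.

**1. Introduction.** In the sandpile model on $\mathbb Z^d$, a site with at least $2d$ grains is *unstable* and may *topple*, sending one grain to each neighbor. A configuration is *stabilizable* if it reaches a stable configuration with finitely many topplings at each site. We take the initial heights independent and Poisson with mean $\rho$. Three thresholds $\rho_{\exp}\le\rho_p\le\rho_c$ then arise. Below $\rho_{\exp}$ the toppled cluster of the origin has an exponential tail, below $\rho_p$ it is finite, and below $\rho_c$ the configuration is stabilizable.

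The bounds $d\le\rho_c\le2d-1$ go back to [7, 14]. Fey, Meester and Redig [6, Theorem 4.2] proved that $\rho_{\exp}>0$. Their argument weighs the cost of one grain per site against the number of lattice animals, and covers a range of densities of order $1/d$. They asked whether $\rho_c<2d-1$, and guessed that toppled sites percolate for $\rho>d$. Hough, Jerison and Levine [11] proved $\rho_c<3$ for $d=2$, where simulations give about $2.1253$ [5]. More recently, Panagiotis and Stauffer [16] proved uniqueness of the infinite toppled cluster, and Bou-Rabee and Panagiotis [3] proved percolation below the critical density for the divisible sandpile. To our knowledge, the leading behavior in $d$ was not known for any of the three thresholds.

We determine it for all three. For all sufficiently large $d$,

$$d-e^{-\sqrt d/100}\ \le\ \rho_{\exp}\ \le\ \rho_p\ \le\ \rho_c\ \le\ d+2\sqrt{d\log d}. \tag{1}$$

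Thus the exponential tail of [6] holds on all but a vanishing fraction of the stabilizable densities, and the guess in [6] is right to leading order. We do not determine the second-order terms, nor whether $\rho_p<\rho_c$.

The upper bound is the harder part. It is known that a background of constant height can be made to explode by rare high sites, through a growth mechanism borrowed from bootstrap percolation [4]. A Poisson configuration, however, contains arbitrarily large empty regions, and these can be much more frequent than the nuclei from which growth starts. The same obstacle appears in polluted bootstrap percolation. Morris [15, Conjecture 4.6] conjectured that sparse pollution cannot stop growth when the threshold $r$ is less than $d$, and Gravner and Holroyd [10] proved this for $r=2$. Our method gives the conjecture for all $r<d$.

Section 2 collects notation and basic facts. In Section 3 we prove the minimum principle and deduce Morris's conjecture. In Section 4 we prove the upper bound in (1), and show that $d<\rho_c<2d-1$ for all $d\ge2$, which answers the second open problem of [6] in every such dimension. In Section 5 we prove the lower bound in (1).

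**2. Toppling numbers and stabilizability.** Throughout, $d\ge2$ and $\mathbb N=\{0,1,\dots\}$. We write $|x|$ for the maximum norm and $B(x,r)=\{y\in\mathbb Z^d:|y-x|\le r\}$. Clusters refer to nearest-neighbor adjacency $x\sim y$. A set is *$\ast$-connected* if it is connected by steps of maximum norm one. For a finite set $C$, let $e(C)$ and $b(C)$ count the edges with two endpoints and with exactly one endpoint in $C$, so that $2e(C)+b(C)=2d|C|$. The toppling matrix acts by

$$\Delta f(x)=\sum_{y\sim x}\bigl(f(x)-f(y)\bigr).$$

Let $\eta\in\mathbb N^{\mathbb Z^d}$ and let $V$ be finite. Topple unstable sites of $V$ until none is left. Let $u_V(x)$ be the number of topplings at $x$, and put $\sigma_V=\eta-\Delta u_V$. We use the following known facts.

- (F1) The function $u_V$ does not depend on the order of topplings, and is nondecreasing in $V$ and in $\eta$. It is the least $\mathbb N$-valued function $u$ that vanishes off $V$ and satisfies $\eta-\Delta u\le2d-1$ on $V$ (the least action principle; see [4]).
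- (F2) The limit $u_\infty=\lim_{V\uparrow\mathbb Z^d}u_V$ is either finite everywhere or infinite everywhere. It is finite exactly when $\eta$ is stabilizable, and then $\eta_\infty=\eta-\Delta u_\infty\le2d-1$ [6, Section 2]. Under a translation invariant product measure this event has probability 0 or 1.
- (F3) If a translation invariant measure is stabilizable, then $\mathbb E\,\eta_\infty(0)=\mathbb E\,\eta(0)$ [6, Lemma 2.10].

Let $\mathcal T_\infty(0)$ be the cluster of the origin in $\{u_\infty>0\}$, and let $\mu_\rho$ be the Poisson product measure with density $\rho$.

DEFINITION 2.1. The values $\rho_c$, $\rho_p$ and $\rho_{\exp}$ are the suprema of those $\rho$ for which, respectively, $\mu_\rho$ is stabilizable, $\mathcal T_\infty(0)$ is a.s. finite, and there is $c>0$ with $\mathbb P_{\mu_\rho}(|\mathcal T_\infty(0)|\ge n)\le e^{-cn}$ for all $n\ge1$.

By (F1), each of these properties persists when $\rho$ is lowered. A *plaquette* is a set $\{x,x+e_1,x+e_2,x+e_1+e_2\}$. It is *full* if $\sigma_V=2d-1$ at its four sites. The case $N=0$ of the next lemma is [6, Lemma 4.3].

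LEMMA 2.2. *If $C\subset\{u_V>0\}$ contains $N$ disjoint full plaquettes, then $\sum_{x\in C}\sigma_V(x)\ge e(C)+N$.*

PROOF. For $x\in C$, let $o(x)$ count the neighbors in $C$ whose last toppling comes after the last toppling of $x$. Then $\sigma_V(x)\ge o(x)$ and $\sum_Co(x)=e(C)$. In a full plaquette, the site that finishes last has $o(x)\le2d-2=\sigma_V(x)-1$. □

**3. A minimum principle.** Call a random set $P\subset\mathbb Z^d$ *local* if one fixed rule decides whether $x\in P$ from the values of an i.i.d. field on $B(x,2)$. A *Bernoulli set* contains the sites independently, all with the same probability.

THEOREM 3.1. *Let $P$ be a local set with $\mathbb P(0\in P)\le q$, where $0<q\le d^{-1000d}$. Let $S$ be a Bernoulli set of positive density, independent of the field defining $P$. There is a random set $I\supset P$ with the following properties.*

(a) *Almost surely all clusters of $I$ are finite. The origin lies in an infinite cluster of $I^c$ with probability at least $1-2^{d+1}\sqrt q$.*

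(b) *Almost surely, for every $u:\mathbb Z^d\to\mathbb N$ satisfying*

$$\Delta u\ge2-d-2d\,\mathbf 1_P, \tag{2}$$

*there is $x\in S\setminus I$ with $u(x)=\min_{I^c}u$ and $\Delta u(x)\le0$.*

Note that the density of $S$ may be arbitrarily small compared with $q$.

The strategy is as follows. If $P$ is empty, the set where $u$ is minimal has no corner, since $\Delta u\le-d$ at a corner. Schonmann's argument for bootstrap percolation [17] shows that a set without corners meets $S$. In general, $u$ may dip near $P$. We cover $P$ by well-separated boxes, in the manner of Gács [9], and compensate the dips by a real-valued barrier supported in these boxes. We then adapt Schonmann's argument.

Put $L_n=d^{100\cdot4^n}$, so that $L_{n+1}=L_n^4$. Let $P^{(0)}=P$. Let $P^{(n+1)}$ consist of those $z\in P^{(n)}$ for which $B(z,L_{n+1})$ contains ten points of $P^{(n)}$ at mutual distances greater than $4L_n$. The event $z\in P^{(n)}$ is determined by the field on $B(z,2L_n)$. Hence $p_n=\mathbb P(0\in P^{(n)})$ satisfies

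$$p_{n+1}\le\bigl((3L_{n+1})^dp_n\bigr)^{10}.$$

Since $(3L_{n+1})^d\le(3L_1)^{4^nd}\le q^{-4^n/2}$, induction gives $p_n\le q^{5^n}$, and so

$$\mathbb P\bigl(P^{(n)}\cap B(x,L_{n+1})\ne\emptyset\bigr)\le q^{5^n/2}. \tag{3}$$

Let $\ell(x)$ be the largest among $L_0$ and those $L_{n+1}$ for which the event in (3) occurs. Call a function of $s$ *negligible* if it is $O(s^{-A})$ for every $A$. By (3), $\mathbb P(\ell(x)>s)$ is negligible. We work on the almost sure event that $\ell$ is finite everywhere.

For each $n$, choose a maximal subset of $P^{(n)}\setminus P^{(n+1)}$ with mutual distances greater than $4L_n$, greedily along a fixed enumeration of $\mathbb Z^d$. Each chosen point has fewer than ten others within distance $L_{n+1}$. We can therefore split the subset into classes $Z_{10n},\dots,Z_{10n+9}$, each with mutual distances greater than $L_{n+1}$. The points of $Z_m$ are the *centers of index $m$*. For $m=10n+j$ with $0\le j\le9$, put

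$$a_m=4L_n,\quad M_m=2d(2a_m+1),\quad r_m=d^{9j}L_n^{5/2},\quad R_m=20d\,r_m,\quad \delta_m=\frac{2^{-m}}{32d}.$$

From $2^m\le L_n^{1/10}$, $2\le d\le L_n^{1/100}$ and $r_{m+1}\ge d^9r_m$, we get

$$\sum_m\delta_m=\frac1{16d},\qquad 6\sum_{l<m}R_l\le r_m,\qquad \frac{R_m}{\delta_m}\le\frac{L_{n+1}}{100},\qquad \delta_m(r_m-a_m)\ge2^{m+2}M_m^2. \tag{4}$$

Every site of $P$ lies in $B(z,a_m)$ for some $m$ and some $z\in Z_m$. We define

$$I=\bigcup_m\bigcup_{z\in Z_m}B(z,R_m),$$

and call $B(z,R_m)$ a box of index $m$.

LEMMA 3.2. *Each site lies in finitely many of these boxes. Every $\ast$-connected subset of $I$ that meets $B(x,1)$ is contained in $B(x,\ell(x)/2)$.*

PROOF. We first show by induction that a $\ast$-connected set covered by boxes of index at most $m$ has diameter at most $4R_m$. For $m=0$ the set lies in a single box. For $m>0$, its pieces outside the boxes of index $m$ have diameter at most $4R_{m-1}$. By (4) they cannot join two such boxes, so the whole set has diameter at most $2R_m+8R_{m-1}+2\le4R_m$.

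If $L_{n+1}>\ell(x)$, the centers with indices $10n,\dots,10n+9$ are farther than $L_{n+1}$ from $x$, and their boxes miss $B(x,\ell(x))$. All remaining indices satisfy $4R_m\le\ell(x)/25$. Both claims follow. □

For $\omega\in\{-1,1\}^d$ and real-valued $f$, we introduce a rounded version of $\Delta$:

$$\Delta_\omega f(x)=\sum_{i=1}^d\Bigl(\bigl\lfloor f(x)-f(x-\omega_ie_i)\bigr\rfloor+\bigl\lceil f(x)-f(x+\omega_ie_i)\bigr\rceil\Bigr).$$

It has two immediate properties:

- (R1) $\Delta_\omega(f+h)=\Delta_\omega f+\Delta h$ if $h$ is integer-valued.
- (R2) $\Delta_\omega f(x)\ge\Delta_\omega g(x)$ if $f(x)=g(x)$ and $f\le g$ at the neighbors of $x$.

LEMMA 3.3. *For each $\omega$ there is $\phi:\mathbb Z^d\to[0,\infty)$ that vanishes on $I^c$ and at all neighbors of $I^c$, and satisfies*

$$\Delta_\omega\phi\ge2d\,\mathbf 1_P-1. \tag{5}$$

The barrier has two parts. Integer-valued ramps carry grains onto $P$, at a cost of at most one per site, and are cut off by cones of small slope. Rounding makes the cut-off free wherever the background slopes stay away from the integers. Such a background is supplied by tents with $d+1$ faces, whose rims detour around smaller boxes. Faces with positively spanning normals occur in Toom's work [18], and detours of this kind in [1].

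PROOF OF LEMMA 3.3. After reflecting coordinates, we may assume $\omega=(1,\dots,1)$.

*Step 1: ramps.* For $z\in Z_m$, let $b_1,\dots,b_{M_m}$ list the integers in $[z_1-a_m,z_1+a_m]$, each $2d$ times. Let $c_1,\dots,c_{M_m}$ be the first $M_m$ integers above $z_1+a_m$ that are congruent to $2^m$ modulo $2^{m+1}$. Put

$$h_z(x)=\sum_j\bigl[(c_j-x_1)_+-(b_j-x_1)_+\bigr],\qquad \kappa_z(x)=\delta_m(r_m-|x-z|)_+,$$

and $\Phi=\sum_z\min\{h_z,\kappa_z\}$. Then $0\le h_z\le2^{m+2}M_m^2$, so $h_z\le\kappa_z$ on $B(z,a_m)$ by (4). Also

$$\Delta h_z(x)=\sum_j\bigl(\mathbf 1_{x_1=b_j}-\mathbf 1_{x_1=c_j}\bigr).$$

Fix $x$. Let $A$ be the set of centers with $\kappa_z(x)>0$ and $h_z(x)\le\kappa_z(x)$, and put $h=\sum_{z\in A}h_z$ and $\kappa=\sum_{z\notin A}\kappa_z$. The set $A$ contains at most one center of each index, and different indices use disjoint congruence classes. If $x\in B(z,a_m)$, then $z\in A$ and $\Delta h_z(x)=2d$. Therefore

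$$\Phi\le h+\kappa\ \text{ with equality at }x,\qquad \Delta h(x)\ge2d\,\mathbf 1_P(x)-1. \tag{6}$$

Cones of equal index are far apart, so $\kappa$ changes by at most $\sum_m\delta_m=1/(16d)$ along any edge.

*Step 2: tents.* Let $v_0=\frac1{4d}(1,\dots,1)$ and $v_i=v_0-\frac12e_i$ for $1\le i\le d$. Then

$$-|x|\le\min_{0\le i\le d}v_i\cdot x\le-\frac{|x|}{4d}. \tag{7}$$

The first inequality holds because $\|v_i\|_1\le3/4$. For the second, call the minimum $-t$. The relation $dv_0+\sum_{i\ge1}v_i=0$ gives $t\ge0$, $v_0\cdot x\le t$ and $v_i\cdot x\le(2d-1)t$. Hence $x_i=2(v_0-v_i)\cdot x$ lies in $[-4dt,4t]$.

For $z\in Z_m$ and $0\le i\le d$, start from the function $f(x)=2r_m+v_i\cdot(x-z)$. For $l=m-1,\dots,0$ in turn, add to $f$ the cone $(6R_l-\delta_l|x-y|)_+$ for every $y\in Z_l$ at which currently $|f(y)|<3R_l$. Call the result $\Psi_{z,i}$.

By (4), the cones added at one stage have disjoint supports. The sum of all added cones lies in $[0,r_m]$ and is $1/(16d)$-Lipschitz for $|\cdot|$. In particular, $\Psi_{z,i}$ is 1-Lipschitz. After stage $l$ we have $|f|\ge3R_l$ on $Z_l$, and later stages add at most $R_l$. So on a box of index $l<m$, either $\Psi_{z,i}\ge R_l$ throughout or $\Psi_{z,i}\le-R_l$ throughout. The 1-Lipschitz function $\Psi_z=\min_i\Psi_{z,i}$ inherits this:

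$$\text{on each box of index }l<m,\quad\Psi_z\ge R_l\ \text{ throughout}\quad\text{or}\quad\Psi_z\le-R_l\ \text{ throughout}. \tag{8}$$

By (7),

$$2r_m-|x-z|\le\Psi_z(x)\le3r_m-\frac{|x-z|}{4d}. \tag{9}$$

Put $\chi=\max\{0,\sup_z\Psi_z\}$ and $\phi=\chi+\Phi$. Then $\phi$ is supported in the union of the sets $B(z,12dr_m)$, so it vanishes where required.

*Step 3: proof of* (5). Fix $x$. If $\Psi_z(x)\le-1$ for all centers $z$, then $\phi=0$ on $B(x,1)$ and $x\notin P$, so (5) holds.

Otherwise, let $z$ be the center of largest index $m$ with $\Psi_z(x)>-1$. It exists and is unique, by (9) and Lemma 3.2. We claim that $\chi=(\Psi_z)_+$ on $B(x,1)$. Other centers $y$ of index at least $m$ have $\Psi_y\le0$ there. If $y$ has index $l<m$ and $\Psi_y$ is positive somewhere on $B(x,1)$, then $B(x,1)\subset B(y,R_l)$. In that case (8) and (9) give $\Psi_z\ge R_l\ge\Psi_y$ on $B(x,1)$. This proves the claim. Choose $i$ with $\Psi_{z,i}(x)=\Psi_z(x)$.

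*First case: $\Psi_z(x)\ge1$.* By (6), $\phi\le\Psi_{z,i}+\kappa+h$ on $B(x,1)$, with equality at $x$. The increments of $\Psi_{z,i}+\kappa$ in direction $e_j$ are within $1/(8d)$ of $v_i\cdot e_j$. They thus lie in $(0,1)$ for $j\ne i$, and in $(-1,0)$ for $j=i$. Every direction then contributes zero to $\Delta_\omega(\Psi_{z,i}+\kappa)(x)$. Now (R1), (R2) and (6) give (5).

*Second case: $|\Psi_z(x)|<1$.* Suppose that $|x-y|\le r_l+1$ for some $y\in Z_l$. Then $\Psi_y(x)\ge1$ by (9), so $l<m$, and this contradicts (8). Hence $\Phi=0$ on $B(x,1)$ and $x\notin P$. Therefore $\phi\le(\Psi_{z,i})_+$ on $B(x,1)$, with equality at $x$. The increments of $(\Psi_{z,i})_+$ lie in $[0,1)$ for $j\ne i$, and in $(-1,0]$ for $j=i$. Only direction $i$ can contribute to $\Delta_\omega$, and it contributes at least $-1$. By (R2), $\Delta_\omega\phi(x)\ge-1$. □

We turn to the growth argument. A *$k$-box* is a product of $d$ finite integer intervals, of which $k$ are declared free and the others are single points. Its *size* is the number of sites in its shortest free side. It is *regular* if no free side has more than twice that number of sites.

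DEFINITION 3.4. A subset $U$ of a $k$-box $Q$ is *cornerless in $Q$* if, for each $x\in U$, every $k$-dimensional cube in $Q$ with a corner at $x$ and edges of length $\ell(x)$ contains another site of $U$. The box $Q$ is *spanned* if every nonempty set that is cornerless in $Q$ meets $S$.

A 0-box is always spanned, since its only site is itself such a cube. A box contained in $S$ is also spanned.

LEMMA 3.5. *For $1\le k\le d$, the probability that a regular $k$-box of size $n$ is not spanned is negligible in $n$, uniformly over such boxes.*

PROOF. Let $Q'$ be a $k$-box of size $s$. An *outer face* of $Q'$ is a $(k-1)$-box $F$ whose addition lengthens one free side of $Q'$ by one. Call $Q'$ *good* if each of its outer faces is spanned and has $\ell\le s$ on it.

If $Q'$ is spanned and good, then $Q'\cup F$ is spanned. Indeed, let $U$ be cornerless in $Q'\cup F$ and disjoint from $S$. Then $U\cap Q'$ is cornerless in $Q'$, and hence empty. Any $(k-1)$-dimensional cube in $F$, with a corner at $x\in U$ and edges of length $\ell(x)$, extends into $Q'$ to a $k$-dimensional cube. So $U$ is cornerless in $F$, and is empty too.

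We use induction on $k$. By the induction hypothesis (not needed for $k=1$) and the tail bound on $\ell$, the probability that a regular $k$-box of size $s$ is not good is negligible in $s$. Note also that a cube can be grown to any regular $k$-box containing it, one outer face at a time, through regular boxes. To do so, always lengthen a shortest side that is still incomplete.

Choose $s_0$ so large that, with probability at least $1/2$, all regular $k$-boxes with a given lowest corner and size at least $s_0$ are good. This event is increasing in $S$. Its probability therefore does not drop when we condition on the cube of size $s_0$ at that corner being contained in $S$. Hence every cube of size at least $s_0$ is spanned with probability at least some fixed $c>0$.

Now let $Q$ be regular of size $n$, and put $t=\lfloor\sqrt n\rfloor$. Define $\ell_t$ like $\ell$, but using only the scales $L_{j+1}\le t$. Then $\ell_t(x)$ is determined by the field on $B(x,2t)$, and $\ell_t=\ell$ on $Q$ outside an event of negligible probability. Place $\lfloor n/(6t)\rfloor$ cubes of size $t$ in $Q$, at mutual distances greater than $4t$. With $\ell_t$ in place of $\ell$, they are spanned independently, each with probability at least $c/2$ for large $n$.

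So, outside an event of negligible probability, $Q$ contains a spanned cube of size $t$. By a union bound, we may also assume that all regular $k$-boxes in $Q$ of size at least $t$ are good. Then $Q$ is spanned. □

PROOF OF THEOREM 3.1. (a) The clusters of $I$ are finite by Lemma 3.2. Suppose that the origin is not in an infinite cluster of $I^c$. By duality in a coordinate plane, some $\ast$-connected set $K\subset I$ contains or encircles the origin in that plane. For $x\in K$, Lemma 3.2 gives $|x|\le\ell(x)/2$, and $\ell(x)>L_0$ because $x\in I$. Hence $P^{(n)}$ meets $B(0,2L_{n+1})$ for some $n$. By (3), this has probability at most $2^d\sum_nq^{5^n/2}\le2^{d+1}\sqrt q$.

(b) By Lemma 3.5 and the Borel–Cantelli lemma, a.s. $B(0,n)$ is spanned for all large $n$. Let $u$ satisfy (2), let $u_*=\min_{I^c}u$, and let $U=\{x\notin I:u(x)=u_*\}$.

Fix $\omega$, take $\phi$ from Lemma 3.3, and put $w=u+\phi$. By (R1), (2) and (5), $\Delta_\omega w\ge1-d$. Every site $x$ therefore has a neighbor $y$ such that

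$$w(y)<w(x),\qquad\text{or}\qquad w(y)=w(x)\ \text{ and }\ y=x-\omega_ie_i\ \text{ for some }i. \tag{10}$$

For otherwise each floor in $\Delta_\omega w(x)$ is at most $-1$ and each ceiling is at most $0$.

Iterating (10) gives an infinite path along which $(w(x),\omega\cdot x)$ decreases strictly in lexicographic order. The path is self-avoiding, so it visits $I^c$, where $w=u\ge u_*$. It follows that $w\ge u_*$ everywhere. Since $\phi$ vanishes at the neighbors of $I^c$, we obtain $\Delta u\le0$ on $U$.

Now start the path at $x\in U$. Then $w=u_*$ along it, so all its steps have the form $-\omega_ie_i$. Its first return to $I^c$ is at a site of $U\setminus\{x\}$, and by Lemma 3.2 that site is within distance $\ell(x)$ of $x$. As $\omega$ was arbitrary, $U\cap B(0,n)$ is cornerless in $B(0,n)$ for every $n$. It is nonempty for large $n$, so $U$ meets $S$. □

In *polluted bootstrap percolation* with threshold $r$, the sites are independently closed with probability $q$, occupied with probability $p$, and vacant otherwise. A vacant site becomes occupied once it has $r$ occupied neighbors. Closed sites never change. The following contains Morris's conjecture, as formulated in [10].

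COROLLARY 3.6. *Let $d>r\ge1$, $0<p\le1/2$ and $0<2q\le d^{-1000d}$. Almost surely, the sites that are never occupied form finite clusters. The origin lies in an infinite cluster of eventually occupied sites with probability at least $1-2^{d+2}\sqrt q$.*

PROOF. Take independent Bernoulli sets $S$ and $P$ with densities $p$ and $q/(1-p)\le2q$. Declare $S$ occupied and $P\setminus S$ closed. Let $u$ be the indicator of the eventually occupied set. Then $\Delta u\ge-2d$ everywhere, and $\Delta u\ge-(r-1)\ge2-d$ off $P$, so (2) holds. Since $u=1$ on $S$, Theorem 3.1(b) gives $u=1$ on $I^c$. Now apply part (a). □

**4. The critical density.** We first prove the upper bound in (1), in a form that applies to general product measures.

THEOREM 4.1. *Let $d\ge10^5$, and let $\mu$ be a translation invariant product measure with*

$$\mu\bigl(\eta(0)\le d+201\sqrt d\bigr)\le d^{-3/2},\qquad\mu\bigl(\eta(0)\ge3d\bigr)>0.$$

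*Then $\mu$ is not stabilizable. In particular, $\rho_c\le d+2\sqrt{d\log d}$ for all sufficiently large $d$.*

The low sites are too frequent for a direct use of Theorem 3.1. We therefore begin with two rounds of reversed topplings, after which low sites are extremely rare. The counting is of the kind used for bootstrap percolation on the hypercube [2].

PROOF OF THEOREM 4.1. Put $k=\lceil100\sqrt d\rceil$ and $h=d+2k+1\le2d$. Let $A_0$ and $S$ be independent Bernoulli sets with densities $2d^{-3/2}$ and $p=\min\{1/2,\mu(\eta(0)\ge3d)\}$. At a given site, the variable $h\mathbf 1_{A_0^c}+d\mathbf 1_S$ is positive with probability at most $1-d^{-3/2}\le\mu(\eta(0)\ge h)$. It exceeds $h$ with probability at most $p$, and it never exceeds $3d$. So we can couple it with $\eta$ in such a way that

$$\eta\ge h\mathbf 1_{A_0^c}+d\mathbf 1_S.$$

For $j=0,1$, let $A_{j+1}$ be the set of sites with more than $k$ neighbors in $A_j$. Then

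$$\Delta\mathbf 1_{A_j}\ge2d\,\mathbf 1_{A_j}-k-2d\,\mathbf 1_{A_{j+1}}.$$

With $g=\mathbf 1_{A_0}+\mathbf 1_{A_1}$, this gives

$$\eta+\Delta g\ge d+1-2d\,\mathbf 1_{A_2}+d\mathbf 1_S. \tag{11}$$

The set $A_2$ is local. There are $2d^2$ sites at graph distance two from the origin, and each is adjacent to at most two neighbors of the origin. If $0\in A_2$, at least $k^2/2\ge m:=5000d$ of them lie in $A_0$. Hence

$$\mathbb P(0\in A_2)\le\binom{2d^2}{m}\bigl(2d^{-3/2}\bigr)^m\le\Bigl(\frac{4e\sqrt d}{m}\Bigr)^m\le d^{-2500d}.$$

Suppose that $\eta$ is stabilizable. By (F2) and (11), the function $u=u_\infty+g$ satisfies

$$\Delta u\ge2-d-2d\,\mathbf 1_{A_2}+d\mathbf 1_S.$$

Thus (2) holds with $P=A_2$, and $\Delta u\ge2$ on $S\setminus P$. Outside a null event, this contradicts Theorem 3.1(b).

Finally, a Poisson variable with mean $\rho$ is at most $\rho-t$ with probability at most $e^{-t^2/(2\rho)}$. For $\rho=d+2\sqrt{d\log d}$, this gives $\mu_\rho(\eta(0)\le d+201\sqrt d)\le d^{-2+o(1)}$. □

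In every dimension, both classical bounds on $\rho_c$ are strict. For $d=2$, the upper inequality below was proved in [11] by a different method.

THEOREM 4.2. *For all $d\ge2$, we have $d<\rho_c<2d-1$.*

PROOF. *Lower bound.* Let $d\le\rho\le d+1$ and $V=\{1,\dots,2n\}^d$, and partition $V$ into plaquettes. Fix one of them, $Q$, and consider the map

$$\eta\mapsto\eta+(2d-1-\sigma_V)\mathbf 1_Q$$

on configurations in $V$. The topplings that stabilize $\eta$ also stabilize its image, and leave $Q$ full. The map is at most $(2d)^4$-to-one. With probability at least $2^{-4}$ we have $\eta\le4d$ on $Q$, and then the map multiplies the Poisson weight by at least $6^{-8d}$. So $Q$ is full with probability at least $4c$, where $c=2^{-6}(2d)^{-4}6^{-8d}$.

Let $T=\{u_V>0\}$. Grains can only leave $V$, so Lemma 2.2 applied to $T$ gives

$$\rho|V|\ge e(V)+c|V|-(2d+1)\,\mathbb E|V\setminus T|.$$

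If $\mu_\rho$ is not stabilizable, then $\mathbb E|V\setminus T|=o(|V|)$ by (F1) and (F2). Letting $n\to\infty$, we find $\rho\ge d+c$.

*Upper bound.* Let $V\supset B(0,1)$ be finite. Suppose that $\sigma_V=2d-1$ on $B(0,1)$ and that $\eta(0)\ge1$. We claim that removing a grain from the origin does not change $u_V$.

Let $u'$ and $\sigma'$ be the new toppling numbers and final heights, and put $v=u_V-u'\ge0$. Then $\Delta v=\sigma'-\sigma_V+\mathbf 1_{\{0\}}$. Suppose that $v\ne0$, and let $F\subset V$ be the set where $v$ is maximal. On $F$ we have $\Delta\mathbf 1_F\le\Delta v$, and on $B(0,1)$ we have $\Delta v\le\mathbf 1_{\{0\}}$. So every site of $F\cap B(0,1)$ other than the origin has all its neighbors in $F$. If $0\in F$, at most one neighbor of the origin is outside $F$, and walking around a unit square shows that none is.

It follows that $\sigma_V+\Delta\mathbf 1_F\le2d-1$ on $V$. Indeed, the left side is at most $\sigma'$ on $F\setminus\{0\}$, and at most $\sigma_V$ elsewhere. Then $u_V-\mathbf 1_F$ violates the least action principle, which proves the claim.

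Removing the grain is injective and multiplies the Poisson weight by at least $1/\rho$. Hence

$$\rho\,\mathbb P\bigl(\sigma_V(0)=2d-2\bigr)\ge\mathbb P\bigl(\sigma_V=2d-1\text{ on }B(0,1)\bigr)-e^{-\rho}.$$

If $\mu_\rho$ is stabilizable, we can let $V\uparrow\mathbb Z^d$ and replace $\sigma_V$ by $\eta_\infty$. By (F3), $\gamma=2d-1-\rho$ satisfies $\mathbb P(\eta_\infty(0)\ne2d-1)\le\gamma$. Thus $\rho\gamma\ge1-3^d\gamma-e^{-\rho}$. For $\rho\ge1$, this gives $\gamma\ge1/(4d+2\cdot3^d)$. □

**5. Sandpile percolation.** It remains to prove the lower bound in (1).

THEOREM 5.1. *For all sufficiently large $d$, there is $c_d>0$ such that, for all $\rho\le d-e^{-\sqrt d/100}$ and all $n\ge1$,*

$$\mathbb P_{\mu_\rho}\bigl(|\mathcal T_\infty(0)|\ge n\bigr)\le e^{-c_dn}.$$

As in [6], we bound the initial mass of a toppled cluster from below. Counting the grains that leave the cluster produces a boundary term. This term pays for the entropy of the cluster after a coarse-graining, in the spirit of [8]. For the entropy we need the following lemma. It adapts the percolation method of counting lattice animals [12]; compare the contour bounds in [13].

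LEMMA 5.2. *For $0<p<1$,*

$$\sum_C(1-p)^{2b(C)}\,p^{b(C)/d}\,\bigl(1-e^{-pd/2}\bigr)^{|C|}\le1,$$

*where the sum runs over the finite connected sets containing the origin.*

PROOF. Give each edge a red mark and a blue mark, all independently with probability $p$. We show that the term for $C$ is at most the probability that $C$ is the cluster of the origin formed by marked edges. These events are disjoint.

Let $E$ be the set of $x\in C$ for which fewer than $d/2$ of the sites $x-e_i$ lie in $C$. Exactly half of the boundary edges leave $C$ in a negative direction, so $|E|\le b(C)/d$. With probability at least $(1-e^{-pd/2})^{|C|}$, every $x\in C\setminus E$ has a red edge to some $x-e_i\in C$. The red edges inside $C$ then split it into at most $|E|$ components. These can be joined by fewer than $|E|$ further edges inside $C$, which are all blue with probability at least $p^{b(C)/d}$. Independently, the boundary edges are all unmarked with probability $(1-p)^{2b(C)}$. □

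PROOF OF THEOREM 5.1. Put $\varepsilon=e^{-\sqrt d/100}$ and $k=\lfloor\sqrt d\rfloor$. By monotonicity, we may take $\rho=d-\varepsilon$. Write $\xi=\eta-\rho$ and $\langle\xi,f\rangle=\sum_x\xi(x)f(x)$. We will use that, for finitely supported $f$ with $|f|\le1$,

$$\mathbb E\,e^{\langle\xi,f\rangle}=\exp\Bigl(\rho\sum_x\bigl(e^{f(x)}-1-f(x)\bigr)\Bigr)\le\exp\Bigl(d\sum_xf(x)^2\Bigr). \tag{12}$$

Let $V$ be finite, and suppose that the cluster $C$ of the origin in $\{u_V>0\}$ is nonempty. No grain has entered $C$, and at least one has left along each boundary edge. By Lemma 2.2, the initial mass of $C$ is at least $e(C)+b(C)=d|C|+b(C)/2$. That is,

$$\langle\xi,\mathbf 1_C\rangle\ge\varepsilon|C|+\tfrac12b(C). \tag{13}$$

We bound the probability that some connected set $C\ni0$ with $|C|=n$ satisfies (13).

Fix $k$ disjoint groups of $k$ coordinates. For each $C$, choose a group $G$ such that at most $b(C)/k$ boundary edges of $C$ have their direction in $G$. Partition $\mathbb Z^d$ into *cells*, which are translates of $\{0,1\}^G$ and have $2^k$ sites. Let $f_C$ be obtained by averaging $\mathbf 1_C$ over each cell. If (13) holds, then

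$$\langle\xi,\mathbf 1_C-f_C\rangle\ge\tfrac12\varepsilon n+\tfrac12b(C)\qquad\text{or}\qquad\langle\xi,f_C\rangle\ge\tfrac12\varepsilon n. \tag{14}$$

*First case.* The graph Laplacian of the discrete cube has spectral gap 2, so $\sum_x(\mathbf 1_C-f_C)^2\le b(C)/(2k)$. Apply (12) to $(\mathbf 1_C-f_C)/(4k)$, and use $d\le2k^2$. The first inequality in (14) then has probability at most

$$\exp\Bigl(-\frac{b(C)}{16k}-\frac{\varepsilon n}{8k}\Bigr).$$

Take $p=1/(40k)$ in Lemma 5.2. For large $d$,

$$(1-p)^2p^{1/d}\ge e^{-1/(16k)},\qquad1-e^{-pd/2}\ge1-e^{-\sqrt d/80}\ge e^{-\varepsilon/(16k)}.$$

Hence $\sum_{|C|=n}e^{-b(C)/(16k)}\le e^{\varepsilon n/(16k)}$. The first case therefore occurs for some $C$ with probability at most $e^{-\varepsilon n/(16k)}$.

*Second case.* Fix the group $G$. For a cell $K$, put

$$Y_K=\bigl(\langle\xi,\mathbf 1_K\rangle-\varepsilon2^k/4\bigr)_+.$$

These variables are independent. The second inequality in (14) implies that the sum of $Y_K$ over the cells meeting $C$ is at least $\varepsilon n/4$. With $\theta=\varepsilon/(8d)$, (12) gives

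$$\mathbb E\bigl[e^{\theta Y_K};\,Y_K>0\bigr]\le\exp\Bigl(-\frac{2^k\varepsilon^2}{64d}\Bigr)=:\pi.$$

Walk around a spanning tree of $C$, starting from $z_0=0$. Let $z_1,\dots,z_m$ be the successive sites at which the walk first visits a cell with $Y_K>0$. They lie in distinct cells, and $\sum_j\|z_j-z_{j-1}\|_1\le2n$. For any $s>0$, the number of such sequences of length $m$ is at most

$$e^{2sn}\Bigl(\sum_{z\in\mathbb Z^d}e^{-s\|z\|_1}\Bigr)^m\le e^{2sn}(1+2/s)^{dm}.$$

For a given sequence, the probability that its $m$ variables $Y_K$ are all positive and sum to at least $\varepsilon n/4$ is at most $e^{-\theta\varepsilon n/4}\pi^m$.

Take $s=\theta\varepsilon/16$. For large $d$ we have $2^k\varepsilon^2\ge e^{\sqrt d/2}$, whereas $d\log(1+2/s)=O(d^{3/2})$. Hence $\pi(1+2/s)^d\le1/2$. Summing over $m\ge1$ and over the groups, we see that the second case occurs for some $C$ with probability at most $k\,e^{-\theta\varepsilon n/8}$.

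If $|\mathcal T_\infty(0)|\ge n$, then for some finite $V$ the cluster $C$ has at least $n$ sites. Summing the two bounds over all sizes from $n$ on gives $\mathbb P(|\mathcal T_\infty(0)|\ge n)\le Ae^{-cn}$, with $A$ and $c>0$ depending only on $d$. In particular, not all sites topple, so $\mathbb P(|\mathcal T_\infty(0)|\ge1)<1$ by translation invariance. We can therefore remove the factor $A$ by decreasing $c$. □

**6. Some open problems.** The bounds (1) confine all three transitions to a window of relative width $O(\sqrt{\log d/d})$. We do not know what happens inside it.

1. *The second-order term.* Is $\rho_c-d$ bounded as $d\to\infty$? Our proof requires most heights to exceed $d$, so in its present form it cannot go below the standard deviation $\sqrt d$ of a single height.
2. *Order of the transitions.* Is $\rho_{\exp}=\rho_p$, and is $\rho_p<\rho_c$? The second question is the first problem of [6] for Poisson heights. By Theorem 4.2, an affirmative answer would follow in any dimension in which $\rho_p\le d$.
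3. *Behavior at the critical value.* For $d\ge2$, it remains open whether $\mu_{\rho_c}$ is stabilizable, which is the third problem of [6].
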